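\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\hh}{\widehat{h}}

\begin{document}

\title[Canonical heights beyond regular automorphisms]{Local and global canonical height functions beyond regular automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Kawaguchi's theory of canonical heights for regular automorphisms in two directions. First, let $f$ be any dominant polynomial self-map of $\Aff^N$ whose dynamical degrees satisfy $\lambda_1>\lambda_2$. We show that $\lambda_1$ is a Pisot number, and we construct a continuous Green function for $f$ over every valued field, with the optimal exponent in the error term. Over a number field, all iterates of $f$ keep their degrees at almost all places, and the Green functions add up to the canonical height. Second, we prove the Northcott property of the canonical height, outside a proper invariant subset, for a class of birational maps of $\PP^N$. This class contains the regular automorphisms in every dimension, and all the maps of De Th\'elin and Vigny in dimension at most three.
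\end{abstract}

\maketitle

\section*{Introduction}
\renewcommand{\theTheorem}{\Alph{Theorem}}

A canonical height measures the growth of the Weil height $h$ along an orbit, and one would like to split it into local Green functions. Kawaguchi \cite{Ka} did this for \emph{regular} automorphisms of $\Aff^N$ over a number field. These are the polynomial automorphisms $f$ of degree $d\ge2$ for which $f$ and $f^{-1}$ have disjoint indeterminacy loci in $\PP^N$. His main theorem has three parts. The map has good reduction at almost all places. The canonical heights $\hh^\pm_f$ exist as limits and are sums of Green functions. Finally, $\hh^+_f+\hh^-_f$ is comparable with $h$, so that each of $\hh_f^\pm$ vanishes exactly at the periodic points.

For a general polynomial map, $\deg f^n$ may be smaller than $d^n$, and then the Green function normalized by $d^n$ is zero \cite[Lemma~1.4]{Ka}. We recall the invariants that replace $d$. Let $N\ge2$, and let $g$ be a dominant rational self-map of $\PP^N$. We set $\deg_j(g)=(H_1^{N-j}\cdot H_2^j)$, where $H_1,H_2$ are the pull-backs of the hyperplane class to the graph of $g$ from the source and from the target. The \emph{dynamical degrees} are $\lambda_j(g)=\lim_n\deg_j(g^n)^{1/n}\ge1$ (see \cite{Da}). We write $\Vert x\Vert=\max_i|x_i|$ and $\log^+t=\log\max\{t,1\}$.

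In \S\S\ref{sec:estimates}--\ref{sec:green} we develop the local theory under a purely numerical hypothesis. We do not assume that $f$ is invertible or algebraically stable, and we impose no condition on its indeterminacy locus.

\begin{Theorem}[cf. Theorem~\ref{thm:pisot} and \S\ref{sec:green}]\label{thm:A}
Let $\Omega$ be an algebraically closed field of any characteristic with a non-trivial absolute value, archimedean or not. Let $f:\Aff^N\to\Aff^N$ be a dominant polynomial map over $\Omega$ with $\lambda:=\lambda_1(f)>\lambda_2(f)$, and fix $\tau$ with $\lambda_2(f)<\tau<\lambda$. Then $\lambda$ is a Pisot number of degree at most $N$, and the following hold.
\begin{enumerate}
\item The limit $G_f(x)=\lim_n\lambda^{-n}\log^+\Vert f^n(x)\Vert$ exists for all $x\in\Aff^N(\Omega)$. The function $G_f$ is continuous and not identically zero, and $G_f\circ f=\lambda G_f$.
\item There are constants $C,c\ge0$ such that, for all $x$ and all $n\ge0$,
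\[
\bigl|\log^+\Vert f^n(x)\Vert-\lambda^nG_f(x)\bigr|\le C\tau^n\bigl(\log^+\Vert x\Vert+c\bigr).
\]
\item There is a set $V^+$ on which $G_f-\log^+\Vert\cdot\Vert$ is bounded, with $f(V^+)\subseteq V^+$ and $\{G_f>0\}=\bigcup_{n\ge0}f^{-n}(V^+)$. On $\{G_f>0\}$, the function $G_f$ is pluriharmonic if $\Omega=\CC$, and locally constant if $\Omega$ is non-archimedean.
\end{enumerate}
\end{Theorem}

For instance, the theorem applies to $f$ or to $f^{-1}$ for every automorphism of $\Aff^3$ with $\lambda_1(f)\ne\lambda_1(f^{-1})$. It is sharp in two respects (\S\ref{sec:examples}). Part (2) can fail for every $\tau<\lambda_2(f)$, and part (1) can fail for automorphisms of $\Aff^3$ with $\lambda_1(f)=\lambda_2(f)$.

The constant $c$ depends on only finitely many polynomial identities. This lets us pass to number fields.

\begin{Theorem}[cf. \S\ref{sec:global}]\label{thm:B}
Let $f:\Aff^N\to\Aff^N$ be a dominant polynomial map over a number field $K$, and suppose that $\lambda_2(f)<\tau<\lambda:=\lambda_1(f)$.
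\begin{enumerate}
\item For all but finitely many places $v$, the map $f$ has $v$-integral coefficients, its reduction $\widetilde f$ satisfies $\deg\widetilde f^{\,n}=\deg f^n$ for every $n$, and Theorem~\textup{\ref{thm:A}(2)} holds at $v$ with $c=0$.
\item For $x\in\Aff^N(\overline K)$, the limit $\hh^+_f(x)=\lim_n\lambda^{-n}h(f^n(x))$ exists and equals $\sum_vn_vG_{f,v}(x)$. There is a constant $C$ such that, for all $x$ and all $n\ge0$,
\[
\bigl|h(f^n(x))-\lambda^n\hh_f^+(x)\bigr|\le C\tau^n(h(x)+1).
\]
\end{enumerate}
\end{Theorem}

Here and below, sums over $v$ run over the places of a number field $K'\supseteq K$ over which the point is defined, with $n_v=[K'_v:\QQ_v]/[K':\QQ]$.

For $N=2$, the Green function over $\CC$ is due to Favre and Jonsson \cite{FJ2}, and the local and global heights to Jonsson and Wulcan \cite{JW}. Their proofs rest on the valuative tree, which is special to surfaces. In higher dimension, continuous Green functions have been constructed under conditions at infinity, such as the weak regularity of Guedj and Sibony \cite{GS}. When $\lambda_1^2>\lambda_2$, Dang and Favre \cite{DF} proved in characteristic zero that $\lambda_1^{-n}\deg f^n$ converges and that $\lambda_1$ is algebraic. Uniform upper bounds for $h(f^n(x))$ are given by Hu and Song \cite{HS}. The analogue of Theorem~\ref{thm:B}(1) for birational maps is false, by an example of Xie \cite[\S1]{Xi}.

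\smallskip
We next consider the third part of Kawaguchi's theorem. Let $f$ be a birational self-map of $\PP^N$ over $K$. Let $d_\pm\ge2$ and $I_\pm$ be the degrees and the indeterminacy loci of $f^{\pm1}$. We consider the following conditions.
\begin{enumerate}
\item[(R1)] $\dim I_+=N-s-1$ and $\dim I_-=s-1$ for some $1\le s\le N-1$.
\item[(R2)] The sets defined inductively by $I_0^\pm=I_\pm$ and $I^\pm_{n+1}=f^{\mp1}(I_n^\pm)$ satisfy $I_n^\pm\cap I_\mp=\emptyset$ for all $n\ge0$.
\item[(R3)] There are $1\le\tau_\pm<d_\pm$ such that $I_n^\pm$ is cut out, as a set, by forms of degree $O(\tau_\pm^n)$.
\end{enumerate}
Conditions (R1) and (R2) define the class of De Th\'elin and Vigny \cite{DV}. They imply (R3) when $I_+$ or $I_-$ is finite, and in particular when $N\le3$. Regular automorphisms satisfy all three conditions (Lemma~\ref{lem:R3}). Let $X^\circ\subseteq\PP^N(\overline K)$ be the set of points whose two-sided orbit is defined and avoids $I_+\cup I_-$.

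\begin{Theorem}[cf. Proposition~\ref{prop:uniform} and \S\ref{sec:northcott}]\label{thm:C}
Suppose that $f$ satisfies \textup{(R1)--(R3)}.
\begin{enumerate}
\item On $X^\circ$, the limits $\hh^\pm_f=\lim_nd_\pm^{-n}h\circ f^{\pm n}$ exist and are sums of local Green functions. There are $C>0$ and $0<\theta<1$ such that $|d_\pm^{-n}h\circ f^{\pm n}-\hh_f^\pm|\le C\theta^n(h+1)$ for all $n\geq 0$.
\item There is an $f$-invariant subset $Z\subseteq X^\circ$, not Zariski dense in $\PP^N$, such that $\hh_f:=\hh^+_f+\hh^-_f$ satisfies
\[
C^{-1}h-C\le\hh_f\le Ch+C\qquad\text{on }X^\circ\setminus Z.
\]
\item For $x\in X^\circ\setminus Z$, we have
\[
\hh^+_f(x)=0\iff\hh^-_f(x)=0\iff x\text{ is periodic}.
\]
\end{enumerate}
\end{Theorem}

For a regular automorphism, $X^\circ=\Aff^N(\overline K)$, and \cite{Ka} shows that $Z$ can be taken empty. In general, $Z$ must contain almost all points of $X^\circ$ on any periodic curve, since heights grow at most polynomially there.

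The functions $\hh_f^\pm$ were constructed by Jonsson and Reschke \cite{JR} for surfaces, and by Gauthier and Vigny \cite{GV} under (R1) and (R2). The lower bound for $\hh_f$ in \cite{GV} assumes an additional height inequality, which, as noted there, does not hold in general. We have not been able to remove (R3) when $2\le s\le N-2$.

As in \cite{Ka}, the comparison in (2) lets us count points in orbits.

\begin{Corollary}[cf. \S\ref{sec:northcott}]\label{cor:D}
In Theorem~\textup{\ref{thm:C}}, let $x\in X^\circ\setminus Z$ be non-periodic. As $T\to\infty$,
\[
\#\{n\in\ZZ\mid h(f^n(x))\le T\}
=\frac{\log(T/\hh_f^+(x))}{\log d_+}+\frac{\log(T/\hh_f^-(x))}{\log d_-}+O(1),
\]
where the implied constant depends only on $f$.
\end{Corollary}

\renewcommand{\theTheorem}{\arabic{section}.\arabic{Theorem}}

\section{Non-archimedean estimates for polynomial maps}\label{sec:estimates}

Let $k$ be an algebraically closed field. A \emph{test field} is an algebraically closed extension $L$ of $k$ with a non-archimedean absolute value that is trivial on $k$. A \emph{test point} is a point $z\in L^N$ for some test field $L$. Linear changes of coordinates over $k$ preserve $\Vert z\Vert$, and $\log^+|P(z)|\le\deg P\cdot\log^+\Vert z\Vert$ for every non-zero $P\in k[X]=k[X_1,\dots,X_N]$.

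The following lemma bounds the roots of a characteristic polynomial by its coefficients, in the spirit of P{\l}oski's work on \L ojasiewicz exponents \cite{Pl}. We write $t^+=\max\{t,0\}$.

\begin{Lemma}\label{lem:resultant}
Let $A,B\in k[X]$ have degrees $\alpha,\beta\ge1$, and let $u\in k^N$ be a vector at which their leading forms do not vanish. Suppose that every system $A=y_1$, $B=y_2$ with $y_1,y_2\in k$ has at most $m$ isolated solutions, counted with multiplicity, on every affine plane in $\Aff^N_k$. Then, for every test point $z\in L^N$ and every $y\in L$,
\[
\sum_{t\,:\,A(z+tu)=y}\Bigl(\log|B(z+tu)|-\frac\beta\alpha\log^+|y|\Bigr)^+\le m\log^+\Vert z\Vert,
\]
where the roots $t$ are counted with multiplicity.
\end{Lemma}

\begin{proof}
Choose linear coordinates $(X',T)$ in which $u$ spans the $T$-axis. Then $A$ is monic in $T$ up to a constant, and
\[
R(X',Y,Z)=\prod_{T\,:\,A(X',T)=Y}\bigl(Z-B(X',T)\bigr)=\sum_{j=0}^\alpha R_j(X',Y)Z^{\alpha-j}
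\]
is a constant multiple of the resultant of $A-Y$ and $B-Z$ with respect to $T$. Give $X',Y,Z$ the weights $1,\alpha,\beta$. The resultant has weighted degree at most $\alpha\beta$, so $\deg_YR_j\le j\beta/\alpha$.

We claim that $\deg_{X'}R\le m$. Restrict $X'$ to a general line with parameter $S$, and give $Y,Z$ general values $y_1,y_2\in k$. Then $R$ becomes a non-zero polynomial in $S$ of degree $\deg_{X'}R$. It is the determinant of multiplication by $y_2-B$ on the free $k[S]$-module $k[S,T]/(A-y_1)$. Hence its degree equals $\dim_kk[S,T]/(A-y_1,B-y_2)$, which is finite and thus at most $m$.

Write $z=(z',t_0)$. The two degree bounds give
\[
\log|R_j(z',y)|\le m\log^+\Vert z\Vert+j\frac\beta\alpha\log^+|y|.
\]
Let $j$ be the number of positive terms in the sum of the lemma. The corresponding $j$ roots of $R(z',y,Z)$ have strictly larger absolute values than the others, so their product has absolute value $|R_j(z',y)|$. The lemma follows.
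\end{proof}

\begin{Proposition}\label{prop:key}
Let $g:\Aff^N\to\Aff^N$ be a dominant polynomial map, and let $\Phi:\Aff^N\to\Aff^M$ be a polynomial map of degree $e\ge1$, both over $k$. For every test point $z$,
\[
\Bigl|\log^+\Vert\Phi(g(z))\Vert-\frac{\deg(\Phi\circ g)}{\deg g}\log^+\Vert g(z)\Vert\Bigr|\le e^2\deg_2(g)\log^+\Vert z\Vert.
\]
\end{Proposition}

\begin{proof}
Let $A$ and $B$ be general $k$-linear combinations of the components of $g$ and of $\Phi\circ g$, respectively. Their degrees are $\alpha=\deg g$ and $\beta=\deg(\Phi\circ g)$, and $1\le\beta\le e\alpha$. Since $k$ is infinite and embeds in the residue field, we may assume that $|A(z)|=\Vert g(z)\Vert$ and $|B(z)|=\Vert\Phi(g(z))\Vert$.

Consider a system $A=y_1$, $B=y_2$ on a plane. Its isolated solutions are isolated intersection points, on the graph of $g$, of $N-2$ divisors of class $H_1$, one of class $H_2$ and one of class $eH_2$. These classes are base point free. By \cite[\S12.2]{Fu}, we may therefore take
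\begin{equation}\label{eq:m}
m=e\deg_2(g)
\end{equation}
in Lemma~\ref{lem:resultant}. We take $y=A(z)$ and keep only the root $t=0$. This gives
\[
\log^+|B(z)|\le(\beta/\alpha)\log^+|A(z)|+m\log^+\Vert z\Vert.
\]
For the other inequality, we exchange $A$ and $B$ and multiply by $\beta/\alpha\le e$.
\end{proof}

\section{Growth of degrees}\label{sec:degrees}

In this section and the next, $f$ is a dominant polynomial self-map of $\Aff^N_k$ with $\lambda=\lambda_1(f)>\lambda_2(f)$. We fix $\sigma$ with $\lambda_2(f)<\sigma<\lambda$, and we set
\[
d_n=\deg f^n,\qquad a_n(x)=\log^+\Vert f^n(x)\Vert.
\]
Then $\deg_2(f^n)=O(\sigma^n)$, and $d_n\ge\lambda^n$ by submultiplicativity. We extend the absolute value $|P|=\exp(\deg P)$ to an algebraic closure of $k(X)$. The resulting test point $\xi=(X_1,\dots,X_N)$ satisfies $a_n(\xi)=d_n$.

\begin{Lemma}\label{lem:w}
We have $d_n=\gamma\lambda^n+O(\sigma^n)$ for some $\gamma>0$. For every non-constant polynomial map $\Phi:\Aff^N\to\Aff^M$, the limit $w(\Phi)=\lim_n\deg(\Phi\circ f^n)/d_n$ exists, and $w(f)=\lambda$. There is a constant $C_\Phi$ such that, for all $n$ and all test points $z$,
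\begin{equation}\label{eq:w}
\bigl|\log^+\Vert\Phi(f^n(z))\Vert-w(\Phi)a_n(z)\bigr|\le C_\Phi\sigma^na_0(z).
\end{equation}
\end{Lemma}

\begin{proof}
Put $t_n=\deg(\Phi\circ f^n)/d_n$. Proposition~\ref{prop:key}, applied to $g=f^n$ and $z=f(\xi)$, gives $d_{n+1}|t_{n+1}-t_n|=O(\sigma^n)$. Thus $w(\Phi)$ exists, and $t_n=w(\Phi)+O((\sigma/\lambda)^n)$. For $\Phi=f$ we have $t_n=d_{n+1}/d_n$. The limit must then be $\lambda$, and the formula for $d_n$ follows by taking products. Finally, \eqref{eq:w} follows from Proposition~\ref{prop:key}, because $a_n(z)\le d_na_0(z)$.
\end{proof}

We set $w=0$ on $k^*$ and $w(0)=-\infty$. For polynomials $P,Q$ we then have
\[
w(PQ)=w(P)+w(Q),\quad w(P+Q)\le\max\{w(P),w(Q)\},\quad w(P\circ f)=\lambda w(P).
\]
Thus $-w$ is a valuation. It is the eigenvaluation of \cite{FJ1,DF}. Since $\max_iw(X_i)=1$, we may assume that $w(X_1)=1$. We put $\ell_n=X_1\circ f^n$, so that $w(\ell_n)=\lambda^n$.

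The next lemma says that the residue field of this valuation is $k$.

\begin{Lemma}\label{lem:residue}
Let $P,Q\in k[X]$ satisfy $w(P)\le w(Q)$ and $w(Q)>0$. Then $w(P-cQ)<w(Q)$ for some $c\in k$.
\end{Lemma}

\begin{proof}
Suppose that $w(P-cQ)=w(Q)$ for all $c\in k$. Extend the absolute value $\exp w$ to an algebraic closure $L$ of $k(X)$. The test point $\xi_*=(X_1,\dots,X_N)\in L^N$ satisfies $a_n(\xi_*)=\lambda^n$.

Fix $n$, and put $c_n=(P/Q)(f^n(\xi_*))\in L$. Then $|c_n-c|=1$ for all $c\in k$. Hence $c_n$ is transcendental over $k$, and the absolute value is trivial on the algebraic closure $k'$ of $k(c_n)$ in $L$. So $\xi_*$ is also a test point over $k'$.

We apply Proposition~\ref{prop:key} over $k'$ to $g=f^n$ and $\Phi=P-c_nQ$. We have $\Phi(f^n(\xi_*))=0$ and $\deg(\Phi\circ f^n)\ge\deg(Q\circ f^n)$. Therefore
\[
\frac{\deg(Q\circ f^n)}{d_n}\,\lambda^n\le\max\{\deg P,\deg Q\}^2\deg_2(f^n).
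\]
Since $w(Q)>0$ and $\sigma<\lambda$, this fails for large $n$.
\end{proof}

The polynomials $\ell_0,\dots,\ell_N$ are algebraically dependent. In a relation among them, two distinct monomials have the same value of $w$. Hence $\lambda$ is algebraic, of degree $r\le N$. Let $\chi(T)=\sum_{i=0}^r\chi_iT^i\in\ZZ[T]$ be its primitive minimal polynomial, with $\chi_r>0$, and set
\[
b_n(x)=\sum_{i=0}^r\chi_ia_{n+i}(x).
\]

\begin{Proposition}\label{prop:recurrence}
There is a constant $C_0\ge1$ such that the following hold for all test points $z$ and all $n\ge0$.
\begin{enumerate}
\item The limit $G(z)=\lim_j\lambda^{-j}a_j(z)$ exists, and $|a_n(z)-\lambda^nG(z)|\le C_0\sigma^na_0(z)$.
\item If $a_n(z)>C_0\sigma^na_0(z)$, then $a_n(z)=\log|\ell_n(z)|$ and $b_n(z)=0$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Take $\Phi=f$ in \eqref{eq:w} and sum the telescoping series.

(2) Let $P,Q,c$ be as in Lemma~\ref{lem:residue}. Suppose that $a_n(z)>C\sigma^na_0(z)$, with $C$ large in terms of $P$ and $Q$. By \eqref{eq:w}, we have $\log^+|Q|>\log^+|P-cQ|$ at the point $f^n(z)$. So $|Q|>1$ and $|P|\le|Q|$ there.

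We apply this to the pairs $(X_j\circ f^i,\ell_i)$ with $0\le i\le r$. This gives $a_{n+i}(z)=\log|\ell_{n+i}(z)|$. Next, the polynomials
\[
\prod_{\chi_i>0}\ell_i^{\chi_i}\qquad\text{and}\qquad\prod_{\chi_i<0}\ell_i^{-\chi_i}
\]
have the same positive value of $w$. We apply the same observation to them in both orders, and we get $b_n(z)=0$.
\end{proof}

\begin{Theorem}\label{thm:pisot}
We have $\sum_i\chi_id_{n+i}=0$ for all large $n$. The number $\lambda$ is an algebraic integer, and its other conjugates have modulus at most $\lambda_2(f)/\lambda<1$.
\end{Theorem}

\begin{proof}
Proposition~\ref{prop:recurrence}(2), applied to $\xi$, gives the recurrence. It also shows that $\deg\ell_n=d_n$ for large $n$.

A non-zero rational solution of the recurrence has the form $\operatorname{Tr}_{\QQ(\lambda)/\QQ}(\zeta\lambda^n)$ with $\zeta\in\QQ(\lambda)^*$. So it involves every root of $\chi$ with a non-zero coefficient. For the solution $(d_n)$, all $\zeta\lambda^n$ with $n$ large lie in the lattice dual to $\sum_{i<r}\ZZ\lambda^i$. Hence $\lambda$ is an algebraic integer. By Lemma~\ref{lem:w}, the other roots of $\chi$ have modulus at most $\sigma$. To improve this bound, we use many roots at once in Lemma~\ref{lem:resultant}.

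After enlarging $k$, we can choose $u\in k^N$ at which none of the leading forms of the $\ell_n$ vanishes. Put $x=f(\xi)\in L^N$, so that $a_n(x)=d_{n+1}$. For $\varrho>0$, let $z_\varrho$ be the test point $x+Tu$, where $L(T)$ carries the Gauss norm of radius $\varrho$. If $\varrho\le2\Vert x\Vert$, then $a_0(z_\varrho)\le d_1+1$ and $a_n(z_\varrho)\ge d_{n+1}$. So there is an $n_0$ such that Proposition~\ref{prop:recurrence}(2) applies, for all $n\ge n_0$, to $x$ and to all these $z_\varrho$.

Let $s_n(\varrho)$ be the number of zeros of $\ell_n(x+tu)$ with $|t|\le\varrho$. It is the right derivative of $\log|\ell_n(z_\varrho)|$ with respect to $\log\varrho$. Hence $(s_n(\varrho))_{n\ge n_0}$ solves the recurrence for each $\varrho\le\Vert x\Vert$. For $n\ge n_0$, all zeros of $\ell_n(x+tu)$ satisfy $0<|t|\le\Vert x\Vert$. Let $\varrho_0$ be the least absolute value of such a zero with $n_0\le n<n_0+r$, and let $\Delta$ be the disc $|t|\le\varrho_0$.

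For $\varrho<\varrho_0$, the recurrence forces $s_n(\varrho)=0$ for all $n\ge n_0$. Thus
\[
\max_{t\in\Delta}|\ell_n(x+tu)|=|\ell_n(x)|=\exp(d_{n+1}).
\]
On the other hand, $s_n:=s_n(\varrho_0)$ is a non-zero integral solution with $s_n\ge0$. So $s_n/\lambda^n$ has a positive limit.

Let $n$ be large. On $\Delta$, the polynomial $\ell_n(x+tu)$ takes each value $y$ with $|y|=\exp(d_{n+1})$ exactly $s_n$ times. We have $|\ell_{n+1}(x+tu)|=\exp(d_{n+2})$ on $\Delta$, outside finitely many open discs of radius $\varrho_0$. The images of these discs under $\ell_n(x+tu)$ lie in finitely many open discs of radius $\exp(d_{n+1})$, and we choose $y$ outside them. Lemma~\ref{lem:resultant} for $(A,B)=(\ell_n,\ell_{n+1})$, with $m$ as in \eqref{eq:m}, now gives
\[
s_n\bigl(d_{n+2}-d_{n+1}^2/d_n\bigr)^+=O(\sigma^n).
\]
The same argument with $A$ and $B$ exchanged gives
\[
s_{n+1}\bigl(d_{n+1}-d_nd_{n+2}/d_{n+1}\bigr)^+=O(\sigma^n).
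\]
Hence $d_{n+2}/d_{n+1}-d_{n+1}/d_n=O(\sigma^n\lambda^{-2n})$, and so $d_n=\gamma\lambda^n+O((\sigma/\lambda)^n)$. The other roots of $\chi$ therefore have modulus at most $\sigma/\lambda$. Finally, we let $\sigma$ tend to $\lambda_2(f)$.
\end{proof}

\section{Green functions over arbitrary valued fields}\label{sec:green}

We now allow absolute values that are non-trivial on $k$. The following standard consequence of tropical geometry lets us approximate a finite piece of an orbit by the orbit of a test point.

\begin{Lemma}\label{lem:shadow}
Let $P_1,\dots,P_m\in k[X]$ include $X_1,\dots,X_N$. There is a finite set $\Sigma\subset k^*$ with the following property. Let $\Omega\supseteq k$ be a field with an absolute value. Then there is a constant $c\ge0$ such that, for every $x\in\Omega^N$, some test point $z$ satisfies
\[
\bigl|\log^+|P_i(x)|-\log^+|P_i(z)|\bigr|\le c\qquad(1\le i\le m).
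\]
One can choose $c$ in terms of the $P_i$ and the absolute values of the elements of $\Sigma$. If $\Omega$ is non-archimedean and these absolute values all equal $1$, one can take $c=0$.
\end{Lemma}

\begin{proof}
For $I\subseteq\{1,\dots,m\}$, the map $(P_i)_{i\in I}$ identifies the locus where exactly the $P_i$ with $i\in I$ are non-zero with a closed subset $V_I$ of $\mathbb G_m^I$. Let $L$ be a test field with $|L^*|=\RR_{>0}$. We use the existence of tropical bases and the fundamental theorem of tropical geometry \cite[\S2.6, \S3.2]{MS}. They give finitely many Laurent polynomials $\sum_\nu c_\nu Y^\nu$ over $k$, vanishing on $V_I$, with the following property. A vector $\omega\in\RR^I$ has the form $(\log|y_i|)_i$ with $y\in V_I(L)$ if and only if, for each of these polynomials, $\max_{c_\nu\ne0}\langle\nu,\omega\rangle$ is attained at least twice. Let $\Sigma$ consist of their non-zero coefficients, for all $I$.

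Let $y\in V_I(\Omega)$ and $\omega=(\log|y_i|)_i$. Each of our polynomials vanishes at $y$. So its two largest values $\langle\nu,\omega\rangle$ differ by at most a constant $c_1$, and $c_1=0$ works in the last case of the lemma. Thus $\omega$ satisfies, up to an error $c_1$, one of finitely many systems of homogeneous linear inequalities whose exact solutions all come from $V_I(L)$. By Hoffman's bound \cite{Ho}, the distance from $\omega$ to the exact solutions is at most a constant times $c_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $k\subseteq\Omega$ be an algebraically closed field over which $f$ is defined. The assertion on $\lambda$ was proved in \S\ref{sec:degrees}. We take $\sigma<\tau$, and we fix an integer $q\ge1$ with
\[
\tau^q\ge4C_0\sigma^q\qquad\text{and}\qquad\lambda^q>6\tau^q.
\]
Let $\Sigma$ and $c$ be given by Lemma~\ref{lem:shadow} for the components of $f^i$, $0\le i\le2q+r$. The constants $C_1,C_2,C_3$ below do not depend on $\Omega$ or on its absolute value.

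\emph{Step 1. A trapping region.} Consider the open set
\[
W=\{x\in\Omega^N\mid a_q(x)+3c>\tau^q(a_0(x)+3c)\}.
\]
Since $d_q>\tau^q$, it contains all sufficiently large multiples of a general vector. We claim that $f^q(W)\subseteq W$, and that
\begin{equation}\label{eq:trap}
|b_i(x)|\le C_1c,\qquad\bigl|a_i(x)-\log^+|\ell_i(x)|\bigr|\le2c\qquad(x\in W,\ i\ge q).
\end{equation}

Let $x\in W$, and let $z$ be the test point given by Lemma~\ref{lem:shadow}. Then
\[
a_q(z)>\tau^q(a_0(z)+2c)-4c\ge4C_0\sigma^qa_0(z).
\]
By Proposition~\ref{prop:recurrence}(1), $\lambda^qG(z)>3C_0\sigma^qa_0(z)$. For all $i\ge q$, it follows that
\[
2C_0\sigma^ia_0(z)<\tfrac23\lambda^iG(z)<a_i(z)<\tfrac43\lambda^iG(z).
\]
Proposition~\ref{prop:recurrence}(2) now gives \eqref{eq:trap} for $q\le i<2q$. Moreover, since $a_q(x)>3c$,
\[
a_{2q}(x)+3c\ge a_{2q}(z)\ge\tfrac12\lambda^q(a_q(x)-c)\ge\tfrac16\lambda^q(a_q(x)+3c).
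\]
Hence $f^q(x)\in W$. Iterating, we get \eqref{eq:trap} for all $i\ge q$.

\emph{Step 2. Convergence.} Let $x\in\Omega^N$. Let $j$ be the least non-negative integer with $f^{jq}(x)\in W$, and put $j=\infty$ if there is none. For $i\le j$ we have $a_{iq}(x)+3c\le\tau^{iq}(a_0(x)+3c)$. Lemma~\ref{lem:shadow} also gives $a_i\le d_i(a_0+c)+c$ on $\Omega^N$ for $i\le2q+r$. We use these two bounds for $n<(j+1)q$, and \eqref{eq:trap} for $n\ge(j+1)q$. This gives
\begin{equation}\label{eq:b}
|b_n(x)|\le C_2\tau^n(a_0(x)+c)\qquad(n\ge0).
\end{equation}

We drop $x$ from the notation. Let $S$ be the shift on sequences. For each root $\mu$ of $\chi$, let $(u_n^\mu)$ be the image of $(a_n)$ under the polynomial $\chi(S)/(\chi'(\mu)(S-\mu))$. Then
\[
a_n=\sum_\mu u_n^\mu\qquad\text{and}\qquad u^\mu_{n+1}-\mu u_n^\mu=b_n/\chi'(\mu).
\]
By \eqref{eq:b}, the sequence $\lambda^{-n}u_n^\lambda$ has a limit, which we call $G_f(x)$. We have
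\[
u^\lambda_n=\lambda^nG_f(x)-\sum_{i\ge n}\frac{\lambda^{n-i-1}b_i}{\chi'(\lambda)},\qquad
u_n^\mu=\mu^nu_0^\mu+\sum_{i<n}\frac{\mu^{n-i-1}b_i}{\chi'(\mu)}.
\]
Since $|\mu|<1$ for $\mu\ne\lambda$, these formulas and \eqref{eq:b} prove (2), with $C$ independent of $\Omega$. In particular, $\lambda^{-n}a_n$ converges to $G_f$ uniformly on bounded sets. So $G_f$ is continuous, and $G_f\circ f=\lambda G_f$.

\emph{Step 3. The set where $G_f>0$.} If $j=\infty$, then $a_n(x)=O(\tau^n)$ and $G_f(x)=0$. If $j<\infty$, the same formulas and \eqref{eq:trap} give
\[
\limsup_{n\to\infty}|a_n(x)-\lambda^nG_f(x)|\le C_3c.
\]
In this case $a_n(x)$ is unbounded, because $f^q(W)\subseteq W$, and so $G_f(x)>0$. Hence $\{G_f>0\}=\bigcup_jf^{-jq}(W)\ne\emptyset$. This completes the proof of (1). In (3), we may take
\[
V^+=\{x\mid G_f(x)>0\text{ and }|a_n(x)-\lambda^nG_f(x)|\le C_3c+1\text{ for all }n\ge0\}.
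\]

Finally, let $G_f(x)>0$. On a small polydisc around $x$, the functions $a_n$ tend uniformly to infinity. By \eqref{eq:trap}, $\ell_n$ has no zero there for large $n$, and $\lambda^{-n}\log|\ell_n|$ converges uniformly to $G_f$. These functions are pluriharmonic if $\Omega=\CC$, and constant on the polydisc if $\Omega$ is non-archimedean.
\end{proof}

\section{Good reduction and global theory of polynomial maps}\label{sec:global}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We use the preceding proof with $k=\overline K$. After enlarging $K$, we may assume that $\Sigma\subset K$. Then Theorem~\ref{thm:A}(2) holds over every valued extension of $(K,v)$, with a constant $C$ independent of $v$ and a constant $c=c_v$. We have $c_v=0$ for almost all $v$.

(1) For almost all $v$, the following also hold: $v$ is finite, $f$ is $v$-integral, and $\deg\widetilde f^{\,n}=d_n$ for $n<q+r$. Fix such a place with $c_v=0$. Let $\xi_v=(X_1,\dots,X_N)$, where $\overline K(X)$ carries the absolute value
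\[
\Bigl|\sum_\nu p_\nu X^\nu\Bigr|=\max_\nu|p_\nu|_v\exp(\nu_1+\dots+\nu_N).
\]
Then $a_n(\xi_v)\le d_n$, with equality if and only if $\deg\widetilde f^{\,n}=d_n$.

Step~1 above applies with $c=0$ to both $\xi_v$ and $\xi$, and both points lie in the corresponding sets $W$. By \eqref{eq:trap}, the sequences $a_n(\xi_v)$ and $d_n$ satisfy the same recurrence of order $r$ for $n\ge q$. They agree for $n<q+r$, so they agree for all $n$.

(2) For a given $x$, at almost all places $v$ we have $\log^+\Vert f^n(x)\Vert_v=0$ for all $n$. So $\sum_vn_vG_{f,v}(x)$ is a finite sum. Adding up the local estimates, we obtain
\[
\Bigl|h(f^n(x))-\lambda^n\sum_vn_vG_{f,v}(x)\Bigr|\le C\tau^n\Bigl(h(x)+\sum_vn_vc_v\Bigr).
\]
The last sum is finite and independent of $x$.
\end{proof}

\begin{Remark}
By Theorem~\ref{thm:B}(2), $\hh_f^+(x)=0$ implies $\limsup_nh(f^n(x))^{1/n}\le\lambda_2(f)$. Matsuzawa and Wang \cite{MW} showed that $h(f^n(x))^{1/n}\to\lambda$ if the orbit visits each proper subvariety only finitely often. So $\hh_f^+$ is positive on such orbits.
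\end{Remark}

\section{Global theory of birational maps}\label{sec:birational}

In this section and the next, $f$ is a birational self-map of $\PP^N$ over $K$. Let $F_\pm:\Aff^{N+1}\to\Aff^{N+1}$ be lifts of $f^{\pm1}$ given by coprime forms of degree $d_\pm$.

Assume (R1) and (R2). If $F_+^n(y)=0$, let $j<n$ be the first time at which $f^j(y)\in I_+$. Since $f^{-1}$ is regular along every $I_i^+$, we get $y\in I_j^+$. Thus the zero locus of $F_+^n$ in $\PP^N$ has codimension at least $s+1$, and so $\deg_s(f^n)=d_+^{sn}$. The same argument applies to $f^{-1}$, and we recover the identity (see \cite{DV})
\begin{equation}\label{eq:degs}
d_+^{sn}=\deg_s(f^n)=\deg_{N-s}(f^{-n})=d_-^{(N-s)n}.
\end{equation}

\begin{Lemma}\label{lem:R3}
If $s\in\{1,N-1\}$, then \textup{(R1)} and \textup{(R2)} imply \textup{(R3)}. A regular automorphism satisfies \textup{(R1)--(R3)}.
\end{Lemma}

\begin{proof}
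By symmetry, it suffices to treat $I_n^+$. It is the image of $I_+$ under a morphism given by forms of degree $d_-^n$. So the sum of the degrees of its components is $O(d_-^{n(N-s-1)})$. An algebraic set is cut out by forms of degree at most this sum. For $s=N-1$ we take $\tau_+=1$. For $s=1$ we take $\tau_+=d_-^{N-2}$, which is less than $d_+=d_-^{N-1}$.

A regular automorphism satisfies (R1) and $f^{\mp1}(I_\pm)\subseteq I_\pm$ by \cite[\S2]{Si}. So the sequences $I_n^\pm$ are decreasing, hence stationary.
\end{proof}

From now on we assume (R1)--(R3). Height is lost only when an orbit comes close to $I_+$. We move this closeness back in time with the Nullstellensatz, as is done for one step in \cite[\S2]{Ka}, and then bound it with the product formula.

\begin{Lemma}\label{lem:liouville}
There are constants $C,A>1$ such that, for all $x\in X^\circ$ and $n\ge1$,
\[
|h(f^{n+1}(x))-d_+h(f^n(x))|\le C\tau_+^nh(x)+A^n.
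\]
\end{Lemma}

\begin{proof}
Let $J_1,\dots,J_l$ be forms over $K$ that generate the radical ideal of $I_+$. For $y\notin I_+$, we set
\[
\delta_v(y)=-\log\max_i\frac{|J_i(y)|_v}{\Vert y\Vert_v^{\deg J_i}}.
\]
For some $M$, every $J_i^M$ lies in the ideal generated by the components of $F_+$. Hence
\begin{equation}\label{eq:loss}
-O(1)\le d_+h(y)-h(f(y))\le M\sum_vn_v\delta_v(y)+O(1).
\end{equation}
It remains to bound the last sum for $y=f^n(x)$.

We call a system of forms over $K$ \emph{small} if their number, their degrees and the affine logarithmic height of the vector of all their coefficients are at most $A^n$. Here $A$ depends only on $f$, and we enlarge it finitely many times. The components of $F_-^n$ are small. We use Cramer's rule in the following form. If a linear system over $K$ has size and height at most $A^n$, then, after enlarging $A$, its kernel has a basis of height at most $A^n$, and it has a solution of such height whenever it has one at all.

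By (R2), the $J_i$ and the components of $F_-^n$ have no common zero in $\PP^N$. Forms of degree at most $D$ with no common zero generate all forms of degree $(N+1)D$ (see \cite{Lz}). Thus a power of each coordinate is a combination of the $J_i$ and the components of $F_-^n$, with small forms as coefficients.

Next, $x\notin I_n^+$, since $f^n(x)\notin I_+$. By (R3), some form $P$ of degree $m\le C\tau_+^n$ vanishes on $I_n^+$ but not at $x$. Then $P\circ F_-^n$ vanishes on $I_+$, so
\begin{equation}\label{eq:P}
P\circ F_-^n=\sum_iB_iJ_i
\end{equation}
for some forms $B_i$. This is a homogeneous linear system over $K$ in the coefficients of $P$ and the $B_i$. Its solutions have a basis consisting of small systems, and one of these has $P(x)\ne0$. We fix it.

Put $\varepsilon_v=\log(\Vert x\Vert_v^m/|P(x)|_v)$. The product formula gives $\sum_vn_v\varepsilon_v=mh(x)$. By smallness, there are $\kappa_v\ge0$ with $\sum_vn_v\kappa_v\le A^n$ such that $\varepsilon_v\ge-\kappa_v$ and, when $y$ is scaled so that $\Vert y\Vert_v=1$,
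\[
\min\{\delta_v(y),-\log\Vert F_-^n(y)\Vert_v\}\le\kappa_v,\qquad
\log|P(F_-^n(y))|_v\le\kappa_v-\delta_v(y).
\]
The first inequality comes from the identities for the powers of the coordinates, and the second from \eqref{eq:P}.

Since $F_-^n(y)$ represents $x$, the second inequality reads
\[
\delta_v(y)\le\kappa_v+\varepsilon_v-m\log\Vert F_-^n(y)\Vert_v.
\]
In both cases allowed by the first inequality, we get $\delta_v(y)\le\varepsilon_v+(m+2)\kappa_v$. We sum over $v$ and apply \eqref{eq:loss}.
\end{proof}

\begin{Proposition}\label{prop:uniform}
Theorem~\textup{\ref{thm:C}(1)} holds. More precisely, if $\widetilde x$ is a lift of $x\in X^\circ$, then the limits $G_v^\pm(\widetilde x)=\lim_nd_\pm^{-n}\log\Vert F_\pm^n(\widetilde x)\Vert_v$ are finite, and $\hh_f^\pm(x)=\sum_vn_vG_v^\pm(\widetilde x)$.
\end{Proposition}

\begin{proof}
By symmetry, we treat only $f$. Since $h\circ f\le d_+h+O(1)$, we have $h(f^i(x))\le Cd_+^i(h(x)+1)$. Choose $0<\epsilon<1$ with $A^\epsilon<d_+$. For $n\ge1$, put $j=\lceil\epsilon n\rceil$, and apply Lemma~\ref{lem:liouville} to the point $f^{n-j}(x)$ and the integer $j$. We obtain
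\[
\Bigl|\frac{h(f^{n+1}(x))}{d_+^{n+1}}-\frac{h(f^n(x))}{d_+^n}\Bigr|
\le C'\Bigl(\frac{\tau_+}{d_+}\Bigr)^j(h(x)+1)+\frac{A^j}{d_+^n}.
\]
The right side is $O(\theta^n(h(x)+1))$ for some $\theta<1$. Summing over $n$ gives the limit and the estimate.

There are constants $e_v\ge0$, almost all zero, such that $d_+^{-n}(\log\Vert F_+^n(\widetilde x)\Vert_v+e_v)$ is non-increasing in $n$. Monotone convergence gives the decomposition. Each term is finite, because the sum is non-negative.
\end{proof}

\section{Arithmetic properties of birational maps}\label{sec:northcott}

Proposition~\ref{prop:uniform} reduces the lower bound for $\hh_f$ to an inequality for a single iterate. We obtain it from Siu's inequality, which was used to bound heights along orbits in \cite{MW,Xi}.

\begin{Lemma}\label{lem:siu}
Put $\kappa=1/(2^NN)$. For every $q\ge1$, there are a proper algebraic subset $Z_q\subset\PP^N$ and a constant $C_q$ such that
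\[
d_+^{-q}h(f^q(x))+d_-^{-q}h(f^{-q}(x))\ge\kappa h(x)-C_q\qquad(x\in X^\circ\setminus Z_q).
\]
\end{Lemma}

\begin{proof}
Let $\Gamma$ be the closure of the image of $(f^{-q},\mathrm{id},f^q)$ in $(\PP^N)^3$. Let $H_-,H_0,H_+$ be the pull-backs of the hyperplane class under the three projections. The $\QQ$-divisor $D=d_+^{-q}H_++d_-^{-q}H_-$ is nef. The classes $d_\pm^qH_0-H_\pm$ are effective, and so is $2H_0-D$. Hence $(D^{N-1}\cdot H_0)\le2^{N-1}$. By \eqref{eq:degs},
\[
(D^N)\ge\frac{(H_+^s\cdot H_-^{N-s})}{d_+^{qs}\,d_-^{q(N-s)}}=\frac{\deg_s(f^{2q})}{d_+^{2qs}}=1.
\]
Siu's inequality \cite[Theorem~2.2.15]{La} says that a difference $D-E$ of nef $\QQ$-divisors is big if $(D^N)>N(D^{N-1}\cdot E)$. So $D-\kappa H_0$ is big, and its height is bounded below outside a proper algebraic subset of $\Gamma$. We let $Z_q$ be the image of that subset under the middle projection.
\end{proof}

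\begin{proof}[Proof of Theorem~\ref{thm:C}]
Part (1) is Proposition~\ref{prop:uniform}. Its case $n=0$ gives the upper bound in (2).

With $C$ and $\theta$ as in (1), we fix $q$ such that $2C\theta^q\le\kappa/2$. Lemma~\ref{lem:siu} then gives $\hh_f\ge\frac\kappa2h-O(1)$ on $X^\circ\setminus Z_q$. We put
\[
Z=\bigcap_{j\in\ZZ}f^j(Z_q\cap X^\circ).
\]
This set is invariant, and it is not Zariski dense. For the Zariski topology, $f$ is a homeomorphism of the Noetherian space $X^\circ$. So the intersection is already attained over $|j|\le j_0$, for some $j_0$. If $x\notin Z$, then $f^j(x)\notin Z_q$ for some $|j|\le j_0$. Passing from $x$ to $f^j(x)$ changes both $h+1$ and $\hh_f$ by bounded factors. This proves (2).

By the definition of $\hh_f^\pm$,
\begin{equation}\label{eq:orbit}
\hh_f(f^n(x))=d_+^n\hh_f^+(x)+d_-^{-n}\hh_f^-(x)\qquad(n\in\ZZ).
\end{equation}
Suppose that $x\notin Z$ and $\hh_f^+(x)=0$. By (2) and \eqref{eq:orbit}, the forward orbit of $x$ has bounded height. It is defined over one number field, so it is finite. Since $f$ is injective on $X^\circ$, the point $x$ is periodic. The same argument works for $\hh_f^-$, and both heights clearly vanish at periodic points.
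\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By Theorem~\ref{thm:C}(3), both $\hh_f^\pm(x)$ are positive. Let $\nu(T)$ be the number of $n\in\ZZ$ for which both terms on the right of \eqref{eq:orbit} are at most $T$. For large $T$, it differs by at most $1$ from the main term in the corollary. By Theorem~\ref{thm:C}(2), the number to be estimated lies between $\nu(T/C')$ and $\nu(C'T)$ for large $T$, where $C'$ depends only on $f$.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{Example}[An automorphism with no regular model]
Let $f(x,y,z)=(y,z,2x+yz^2)$ over $\QQ$. The degrees of $f^n$ are $1,3,7,17,\dots$ and satisfy $d_{n+2}=2d_{n+1}+d_n$. Those of $f^{-n}$ are $1,3,5,11,\dots$ and satisfy $d_{n+2}=d_{n+1}+2d_n$. Hence
\[
\lambda_1(f)=1+\sqrt2>2=\lambda_1(f^{-1})=\lambda_2(f),
\]
and Theorems~\ref{thm:A} and~\ref{thm:B} apply. No positive power of $\lambda_1(f)$ is an integer, so no iterate of $f$ is birationally conjugate to a regular automorphism. On the coordinate axes, $f^3$ is multiplication by $2$. Thus, in contrast with the regular case, $G_f$ can vanish on unbounded orbits.
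\end{Example}

\begin{Example}[The exponent is optimal]
Let $m\ge e\ge2$ be integers, and let
\[
f(x,y)=\bigl(x^e+y,\ y(x^e+y)^m\bigr).
\]
The topological degree of $f$ is $\lambda_2(f)=e$. Let $p_n,q_n$ be the degrees of the two components of $f^n$. For $n\ge1$ we have $q_n>ep_n$, so $p_{n+1}=q_n$ and $q_{n+1}=(m+1)q_n$. Thus $\lambda_1(f)=m+1>e$. On the line $y=0$ we have $\log^+\Vert f^n(x,0)\Vert=e^n\log^+|x|$ and $G_f=0$. So the estimates in Theorems~\ref{thm:A}(2) and~\ref{thm:B}(2) fail for every $\tau<\lambda_2(f)$.
\end{Example}

\begin{Example}[The hypothesis is sharp]
Put $\omega=(3+4i)/5$, which has modulus $1$ and is not a root of unity. Let $f=\varphi\circ f_0\circ\varphi^{-1}$, where
\[
f_0(x,y,t)=(y,\ y^2+x,\ \omega t),\qquad\varphi(x,y,t)=(x+(t-1)y^2,\ y,\ t).
\]
Then $f$ is an automorphism of $\Aff^3$ with $\lambda_1(f)=\lambda_2(f)=2$.

For $t_0\in\CC$ with $|t_0|=1$, we write $f_0^n(0,2,t_0)=(x_n,y_n,t_n)$. Then $0\le x_n\le y_n$, and $2^{-n}\log y_n$ has a limit $g>0$. By Baire's theorem, we can choose $t_0$ so that each of the inequalities $|t_n-1|>1$ and $|t_n-1|<1/y_n$ holds for infinitely many $n$. Put $p=\varphi(0,2,t_0)$. Along these two sets of integers, $2^{-n}\log^+\Vert f^n(p)\Vert$ tends to $2g$ and to $g$, respectively. So the limit in Theorem~\ref{thm:A}(1) does not exist at $p$.
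\end{Example}

\end{document}
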